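# Subexponential linear programs match the Goemans–Williamson bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Sherali–Adams linear program with $n^{1-\delta}$ levels approximates Max Cut within $0.87856\ldots-O(\delta^2)$. For every constraint satisfaction problem, it is as strong as the basic semidefinite relaxation on every instance, up to an additive error $O(\delta^2)$. We also prove that if every $k$ points of an $n$-point metric space are Euclidean, where $k\ge \mathrm{polylog}\,n$, then the whole space has Euclidean distortion $O(\sqrt{\log n/\log k})$. This bound is optimal. It follows that, for every fixed $\alpha>0$, $n^\alpha$ levels approximate general Sparsest Cut within $O(\sqrt{\log n})$. These results answer the three open problems of Hopkins, Schramm and Trevisan. The proofs use $L_p$ estimates for the heat semigroup generated by a semidefinite dual certificate.

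## 1. Introduction

Trevisan [Tre09] observed that the main difficulty in approximating Max Cut is certifying that a graph has no large cut. The certificates behind his spectral algorithm are dual solutions of the Goemans–Williamson semidefinite program (SDP), and he judged linear programs (LPs) unlikely to help. We show that LPs of size $\exp(n^{1-\Omega(1)})$ can reproduce all such certificates to any fixed accuracy.

A *level-$k$ Sherali–Adams solution* over the alphabet $[q]$ is a family of distributions $\mu_S$ on $[q]^S$, for $S\subseteq[n]$ with $|S|\le k$, that have consistent marginals. We write $\tilde{\mathbb E}$ for the associated linear functional. Optimizing over these solutions is an LP of size $(qn)^{O(k)}$, and $\mathrm{SA}_k$ denotes its value.

For a weighted graph, $\mathrm{mc}$ is the maximum cut and $\mathrm{sdp}$ is the Goemans–Williamson value, both as fractions of the total weight. By [GW95], $\mathrm{mc}\ge c_{\rm GW}\cdot\mathrm{sdp}$, where $c_{\rm GW}=0.87856\ldots$

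### Previous results

**Lower bounds.** To achieve ratio $1/2+\varepsilon$ for Max Cut, the Lovász–Schrijver LP hierarchy needs $\Omega(n)$ rounds [STT07]. Sherali–Adams needs $n^{\Omega(1)}$ levels [CMM09], and every LP relaxation needs size $\exp(n^{\Omega(1)})$ [KMR17].

**Upper bounds.** O'Donnell and Schramm [OS19] showed that Sherali–Adams gives nontrivial certificates on graphs with small nontrivial eigenvalues. Kothari and Lin [KL26] extended their work on random and semirandom instances.

The best worst-case result I know is due to Hopkins, Schramm and Trevisan [HST20]: $n^\alpha$ levels give ratio $1/2+\varepsilon(\alpha)$, for a small $\varepsilon(\alpha)>0$. They asked whether subexponential LPs can:

1. beat the random assignment for every 2-CSP;
2. match the SDP guarantees for Max Cut near value $1$ and near value $1/2$;
3. certify expansion as well as the second eigenvalue does.

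**Metrics.** Arora et al. [ALN+12] asked how well a metric space embeds when all its $k$-point subsets embed well. For isometrically embeddable subsets, Charikar, Makarychev and Makarychev [CMM10] proved the upper bound $O(\log(n/k))$. They also proved the lower bound $\Omega(\log n/(\log k+\log\log n))$ for $\ell_1$. Their expander construction gives the square root of this lower bound for $\ell_2$. For $k=n^\alpha$, the answer was therefore only known to lie between a constant and $\log n$.

### New results

Throughout, for $0<\alpha\le1$,
$$\theta=\theta(\alpha)=\alpha(2-\alpha)=1-(1-\alpha)^2 .$$
Terms $o(1)$ tend to zero as $n\to\infty$ with the other parameters fixed, uniformly over instances.

**Theorem 1 (Max Cut).** Fix $0<\alpha<1$ and let $k\ge n^\alpha$. Every weighted $n$-vertex graph satisfies
$$1-\mathrm{SA}_k\ \ge\ \theta\,(1-\mathrm{sdp})-o(1).$$
Consequently:

- (a) $\mathrm{mc}/\mathrm{SA}_k\ge \big(\theta/c_{\rm GW}+2(1-\theta)\big)^{-1}-o(1)$.
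- (b) If $\mathrm{SA}_k\ge1-\varepsilon$, then $\mathrm{mc}\ge1-\sqrt{\varepsilon/\theta}-o(1)$.
- (c) If $\alpha=1-\sqrt\varepsilon$, $\mathrm{SA}_k\ge\frac12+\varepsilon$ and $n$ is large, then $\mathrm{mc}\ge\frac12+\Omega(\varepsilon/\log(1/\varepsilon))$.

Parts (b) and (c) answer question 2. For large $n$, part (a) gives these ratios:

| Levels | $n^{1/4}$ | $n^{1/2}$ | $n^{0.9}$ | $n^{0.971}$ |
|---|---|---|---|---|
| Ratio at least | 0.616 | 0.738 | 0.871 | 0.878 |

Next, an instance of a constraint satisfaction problem (CSP) of arity $r\ge2$ is a weighted average of functions $[q]^S\to[0,1]$ with $|S|\le r$. Let $\mathrm{SDP}$ be its maximum value over those level-$r$ solutions for which the second-moment matrix of the functions $1$ and $\mathbf 1[x_i=a]$ is positive semidefinite (PSD). This relaxation is at least as tight as Raghavendra's basic SDP [Rag08].

**Theorem 2 (all CSPs).** For all $q,r$ there is a constant $C$ with the following property. For fixed $0<\delta<1$ and $k\ge n^{1-\delta}$, every instance satisfies
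$$\mathrm{SA}_k\le \mathrm{SDP}+C\delta^2+o(1).$$

Together with Håstad's theorem that the SDP beats the random assignment for every 2-CSP [Hås08], this answers question 1.

Under the Unique Games Conjecture, whose proof was recently announced [Ope26], it is NP-hard to beat the ratio of the basic SDP for any CSP [Rag08]. Given that result and $\mathrm P\ne\mathrm{NP}$, *subexponential LPs come arbitrarily close to the best polynomial-time approximation ratio of every Max-CSP*. Our proofs do not use the conjecture.

Theorems 1 and 2 follow from a statement about matrices. A symmetric matrix is *$k$-locally PSD* if all its principal submatrices of order at most $k$ are PSD.

**Theorem 3 (local positivity implies global positivity).** Let $k\ge2$ and $0<\alpha\le1$. Let $X$ be an $n\times n$ $k$-locally PSD matrix with unit diagonal. There is a PSD matrix $Y$ with unit diagonal such that
$$|X_{ij}-\theta Y_{ij}|\le 1-\theta+\frac{6n^\alpha}{k-1}\qquad\text{for all }i,j .$$

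The same method settles the Euclidean local–global problem for $k\ge\mathrm{polylog}\,n$. Write $c_2(V)$ for the least distortion of an embedding of $V$ into Hilbert space.

**Theorem 4 (locally Euclidean metrics).** Let $\max\{2,(\ln n)^{11}\}\le k\le n$. Let $V$ be a metric space with at most $n$ points, in which every subset of at most $k$ points embeds isometrically in Hilbert space. Then
$$c_2(V)=O\big(\sqrt{\log n/\log k}\,\big).$$

This matches the lower bound of [CMM10].

For nonnegative weights $g$ on pairs, let $L_g$ be the Laplacian, so that $f^{\mathsf T}L_gf=\sum_{i<j}g_{ij}(f_i-f_j)^2$. Sparsest Cut with capacities $g$ and demands $h$ minimizes $\sum g_{ij}d_{ij}/\sum h_{ij}d_{ij}$ over cut metrics $d$. Its level-$k$ relaxation uses $d_{ij}=\tilde{\mathbb E}\,\mathbf 1[x_i\ne x_j]$, and is an LP after homogenization.

**Corollary 5 (Sparsest Cut).** Fix $0<\alpha<1$, let $k\ge n^\alpha$, and let $n$ be large.

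- (a) If $L_g\succeq\lambda L_h$, the level-$k$ relaxation has value $\Omega(\alpha\lambda)$.
- (b) Its integrality gap is $O_\alpha(\sqrt{\log n})$.

In (a), take $h_{ij}=\deg(i)\deg(j)/\sum_v\deg(v)$ and let $\lambda$ be the normalized spectral gap. This answers question 3, however small the gap is. Part (b) matches the gap $\Theta(\sqrt{\log n})$ of the Goemans–Linial SDP [CNR24]. The best previous bound I know for these LPs is $O(\log n)$ [LLR95].

Finally, Sherali–Adams simulates constant-degree sum-of-squares proofs whose coefficients are bounded. Write $x^S=\prod_{i\in S}x_i$.

**Theorem 6 (sums of squares).** Fix an integer $d\ge1$ and $0<\varepsilon<1$. Let $f(x)=\sum_{|S|,|T|\le d}G_{ST}x^Sx^T$ on $\{\pm1\}^n$, where $G\succeq0$ and $\sum|G_{ST}|\le1$. Every Sherali–Adams solution of level $k\ge n^{1-\varepsilon/(10d)}$ satisfies $\tilde{\mathbb E}f\ge-\varepsilon-o(1)$.

### The idea

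An SDP certificate is a sum of squares of linear forms. By sampling, Sherali–Adams can verify that a square is almost nonnegative, provided the coefficient vector has $\ell_1$ norm much smaller than $\sqrt k$. A general unit vector has $\ell_1$ norm about $\sqrt n$, so this alone gives nothing.

We therefore weaken the certificate by the factor $\theta$. The weakened matrix generates a contraction semigroup on $L_p$ for $p=2/\alpha$, so its square root is bounded on $L_p$. The rows of the square root then have $\ell_1$ norm $O(n^{\alpha/2})$ on average, which is small enough.

## 2. Tools

The first lemma is Maurey's sampling argument. Kothari and Lin [KL26] use it for Sherali–Adams moments.

**Lemma 7.** If $X$ is $k$-locally PSD and $k\ge2$, then every vector $u$ satisfies
$$u^{\mathsf T}Xu\ge-\frac1{k-1}\Big(\sum_j|u_j|\sqrt{X_{jj}}\Big)^2 .$$

*Proof.* A row with $X_{jj}=0$ vanishes, by the $2\times2$ minors, so we discard such rows. Let $W=\sum_j|u_j|\sqrt{X_{jj}}$. We may assume $W>0$.

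Choose $j$ with probability $|u_j|\sqrt{X_{jj}}/W$, and set $Z=W\operatorname{sgn}(u_j)e_j/\sqrt{X_{jj}}$. Then $\mathbb EZ=u$ and $Z^{\mathsf T}XZ=W^2$. A sum of $k$ independent copies of $Z$ has at most $k$ nonzero coordinates, so the form of $X$ is nonnegative on it. Taking expectations gives $kW^2+k(k-1)u^{\mathsf T}Xu\ge0$. ∎

From now on $p=2/\alpha\ge2$, so that $\theta=4(p-1)/p^2$. Write $a^{[s]}=\operatorname{sgn}(a)|a|^s$, applied coordinatewise to vectors. The lower bound in the next lemma is the Stroock–Varopoulos inequality [Var85]. Its use for Schrödinger semigroups is classical [LS96].

**Lemma 8.** For real $a,b$, let $Z=(a^{[p/2]}-b^{[p/2]})^2$. Then
$$\theta Z\le(a-b)(a^{[p-1]}-b^{[p-1]})\le2Z .$$

*Proof.* Assume $a\ge b$. By Cauchy–Schwarz,
$$Z=\Big(\frac p2\int_b^a|x|^{p/2-1}dx\Big)^2\le\frac{p^2}4(a-b)\int_b^a|x|^{p-2}dx=\frac{(a-b)(a^{[p-1]}-b^{[p-1]})}{\theta}.$$
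For the upper bound, put $S=|a|^p+|b|^p$ and $T=|a||b|^{p-1}+|b||a|^{p-1}$. Then $2|ab|^{p/2}\le T\le S$. If $ab\ge0$, the product equals $S-T\le Z$. If $ab<0$, it equals $S+T\le2S\le2Z$. ∎

Given positive weights $m_i$ on at most $n$ indices, define
$$D=\operatorname{diag}(m),\qquad |m|=\sum_i m_i,\qquad \|f\|_p^p=\sum_im_i|f_i|^p,\qquad R_i=(|m|/m_i)^{1/p}\ge1 .$$
For a matrix $T$, let $\|T\|_p$ be the corresponding operator norm. Let $\|T\|_\infty$ be its largest absolute row sum.

**Lemma 9.**

- (a) We have $\sum_j|T_{ij}|\le R_i\|T\|_p$ and $\sum_im_iR_i^2\le n^\alpha|m|$.
- (b) If $(f^{[p-1]})^{\mathsf T}DTf\ge-c\|f\|_p^p$ for all $f$, then $\|e^{-tT}\|_p\le e^{ct}$ for all $t\ge0$.
- (c) Let $M\succeq0$ and $A=D^{-1}M$. Then $A$ has the square root
$$B=\frac1{2\sqrt\pi}\int_0^\infty(I-e^{-tA})\,t^{-3/2}\,dt, \tag{1}$$
and the rows $b_i$ of $B$ satisfy $M=\sum_im_ib_ib_i^{\mathsf T}$.

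*Proof.* (a) Let $s_j=\operatorname{sgn}T_{ij}$. Then $m_i(\sum_j|T_{ij}|)^p\le\|Ts\|_p^p\le\|T\|_p^p|m|$. By concavity, $\sum_i m_iR_i^2=|m|^\alpha\sum_im_i^{1-\alpha}\le n^\alpha|m|$.

(b) For $f_t=e^{-tT}f$, we have
$$\frac d{dt}\|f_t\|_p^p=-p\,(f_t^{[p-1]})^{\mathsf T}DTf_t\le pc\|f_t\|_p^p .$$
Integrating gives the claim.

(c) The matrix $A$ is self-adjoint and nonnegative for the inner product given by $D$. Formula (1) holds for nonnegative scalars, so it gives the self-adjoint square root of $A$. Hence $DB=B^{\mathsf T}D$, and $M=DB^2=B^{\mathsf T}DB$. ∎

## 3. Locally PSD matrices and Max Cut

### Proof of Theorem 3

Put $\eta=6n^\alpha/(k-1)$. Let $\mathcal E$ be the compact convex set of PSD matrices with unit diagonal. The diagonal entries need no argument, so we need $Y\in\mathcal E$ such that
$$1-\sigma X_{ij}\ge\theta(1-\sigma Y_{ij})-\eta\qquad\text{for all }i<j,\ \sigma=\pm1 . \tag{2}$$
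By the minimax theorem, it suffices to fix a probability distribution $w$ on triples $(i,j,\sigma)$ and satisfy (2) on average over $w$. Define
$$L=\sum w_{ij\sigma}(e_i-\sigma e_j)(e_i-\sigma e_j)^{\mathsf T},$$
and let $Y$ minimize $\langle L,Y\rangle$ over $\mathcal E$. The averaged inequality is
$$\langle L,X\rangle\ge\theta\langle L,Y\rangle-2\eta . \tag{3}$$
Let $m_i=L_{ii}$, so that $|m|=2$. Discard the indices with $m_i=0$.

**Step 1: the certificate.** The identity matrix is strictly feasible. SDP duality therefore gives a vector $y$ with $L-\operatorname{diag}(y)\succeq0$ and $(L-\operatorname{diag}(y))Y=0$.

Thus $y_i=(LY)_{ii}$. This is the sum of $w_{ij\sigma}(1-\sigma Y_{ij})$ over the triples involving $i$. In particular, $0\le y_i\le2m_i$ and $\sum_i y_i=\langle L,Y\rangle$. Set
$$M=L-\theta\operatorname{diag}(y)=(1-\theta)L+\theta(L-\operatorname{diag}(y))\succeq0,\qquad A=D^{-1}M .$$
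We have $|M_{ii}|\le m_i$ and $\sum_{j\ne i}|M_{ij}|\le m_i$. By Jensen's inequality and the symmetry of $M$,
$$\|Af\|_p^p\le2^{p-1}\sum_{i,j}|M_{ij}||f_j|^p\le2^p\|f\|_p^p .$$
So $\|A\|_p\le2$.

**Step 2: the semigroup contracts $L_p$.** Apply Lemma 8 to each triple, with $a=f_i$ and $b=\sigma f_j$. Then use $L\succeq\operatorname{diag}(y)$:
$$(f^{[p-1]})^{\mathsf T}Lf\ \ge\ \theta\,(f^{[p/2]})^{\mathsf T}Lf^{[p/2]}\ \ge\ \theta\sum_iy_i|f_i|^p .$$
This says that $(f^{[p-1]})^{\mathsf T}Mf\ge0$. By Lemma 9(b), $\|e^{-tA}\|_p\le1$.

**Step 3: the square root has short rows.** Since $I-e^{-tA}=\int_0^tAe^{-sA}ds$, Steps 1 and 2 give $\|I-e^{-tA}\|_p\le\min\{2t,2\}$. Formula (1) then gives $\|B\|_p\le4/\sqrt\pi$. By Lemma 9(a),
$$\sum_im_i\Big(\sum_j|B_{ij}|\Big)^2\le\frac{16}\pi\,n^\alpha|m|=\frac{32}\pi\,n^\alpha .$$

**Step 4: sampling.** By Lemmas 9(c) and 7,
$$\langle L,X\rangle-\theta\langle L,Y\rangle=\langle M,X\rangle=\sum_im_i\,b_i^{\mathsf T}Xb_i\ge-\frac{32\,n^\alpha}{\pi(k-1)}\ge-2\eta .$$
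This proves (3). ∎

### Proof of Theorem 1

Take an optimal level-$k$ solution with values in $\{\pm1\}$. The matrix $X_{ij}=\tilde{\mathbb E}x_ix_j$ is $k$-locally PSD with unit diagonal.

Apply Theorem 3 with exponent $\alpha-1/\sqrt{\ln n}$. This changes $\theta$ by $o(1)$ and makes $\eta=o(1)$. Averaging (2) with $\sigma=-1$ over the edges gives $1-\mathrm{SA}_k\ge\theta(1-\mathrm{sdp})-o(1)$.

(a) We have $\mathrm{sdp}\le\mathrm{mc}/c_{\rm GW}$ and $\mathrm{mc}\ge1/2$. Hence
$$\mathrm{SA}_k\le\theta\,\mathrm{sdp}+1-\theta+o(1)\le\big(\theta/c_{\rm GW}+2(1-\theta)+o(1)\big)\,\mathrm{mc}.$$

(b) Here $\mathrm{sdp}\ge1-\varepsilon/\theta-o(1)$. Hyperplane rounding [GW95] leaves an edge of SDP value $1-z$ uncut with probability $\frac2\pi\arcsin\sqrt z\le\sqrt z$. The claim follows by concavity of the square root.

(c) Here $1-\theta=\varepsilon$. Since $\mathrm{sdp}\ge1/2$, we get $\mathrm{SA}_k\le\mathrm{sdp}+\varepsilon/2+o(1)$. So $\mathrm{sdp}\ge\frac12+\varepsilon/3$ for large $n$. Charikar and Wirth [CW04] proved that $\mathrm{sdp}\ge\frac12+\gamma$ implies $\mathrm{mc}\ge\frac12+\Omega(\gamma/\log(1/\gamma))$. ∎

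## 4. All CSPs: proof of Theorem 2

We may assume $\delta<1/2$, since otherwise the claim holds with $C=4$. We first make the moment matrix PSD and then repair the local distributions. The repair is a smoothing argument in the spirit of [RS09]. Constants in this section depend only on $q$ and $r$.

**Making the moments PSD.** Let $1,\chi_1,\dots,\chi_{q-1}$ be a real orthonormal basis for the uniform measure on $[q]$. Then $|\chi_a|\le\sqrt q$.

Given a level-$k$ solution $\mu$, let $X$ be the second-moment matrix of the functions $1$ and $\chi_a(x_i)$. Index these functions by $\emptyset$ and $ia$. The matrix $X$ is $k$-locally PSD, has order at most $qn$, and has diagonal entries at most $q$.

Set aside the zero rows of $X$ and scale the rest to unit diagonal. Apply Theorem 3 with $\alpha=1-2\delta$, and scale back. We obtain $Y\succeq0$ with $Y_{\emptyset\emptyset}=1$, such that every entry of $E=Y-X$ has absolute value at most
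$$\xi=8q\delta^2+o(1).$$

**Repairing the distributions.** For $|S|\le r$, define a signed measure on $[q]^S$ by
$$\nu_S(x)=q^{-|S|}\Big(\sum_{i\in S}\sum_aE_{\emptyset,ia}\,\chi_a(x_i)+\sum_{\substack{i,j\in S\\ i<j}}\sum_{a,b}E_{ia,jb}\,\chi_a(x_i)\chi_b(x_j)\Big).$$
Each $\chi_a$ has mean zero. These measures therefore have total mass zero and consistent marginals. They also satisfy $|\nu_S(x)|\le C_1\xi q^{-|S|}$.

Let $Y'$ be the second-moment matrix of $\mu+\nu$. By orthonormality, $Y'$ agrees with $Y$ except in the $n$ diagonal blocks $(ia,ib)_{a,b}$. In those blocks the entries differ by $O(\xi)$. Hence $Y'\succeq-C_2\xi I$.

Let $\gamma=\max\{C_1,C_2\}\,\xi$. If $\gamma>1$, the theorem is trivial. Otherwise put
$$\mu'_S=(1-\gamma)(\mu_S+\nu_S)+\gamma\cdot\mathrm{uniform}.$$
These are consistent probability distributions. Their second-moment matrix is $(1-\gamma)Y'+\gamma I\succeq0$. The indicators $\mathbf 1[x_i=a]$ are linear combinations of our basis functions, so $\mu'$ is feasible for the SDP.

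Each $\mu'_S$ is within $O(\xi)$ of $\mu_S$ in total variation. The objective value therefore changes by $O(\xi)$. ∎

## 5. Locally Euclidean metrics

Theorem 3 has an additive error, whereas an embedding must be accurate at every scale. To obtain a multiplicative error, we adapt the weights $m_i$ to the metric and bound how far the semigroup spreads.

### 5.1 Bounded aspect ratio

**Proposition 10.** Let $(V,d)$ have at most $n$ points, with all nonzero distances in $[1,\Delta]$. Suppose every subset of at most $k$ points is Euclidean, and
$$k-2\ge150\,\theta^{-1}n^\alpha(1+\ln\Delta)^2 .$$
Then $c_2(V)^2\le10/\theta$.

*Proof.* We use the duality theorem of Linial, London and Rabinovich [LLR95]. It states that $c_2(V)^2\le K$ if all nonnegative weights $g,h$ with $L_g\succeq L_h$ satisfy $H\le KG$, where
$$G=\sum_{i<j}g_{ij}d_{ij}^2,\qquad H=\sum_{i<j}h_{ij}d_{ij}^2 .$$
Fix such $g$ and $h$, and set
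$$\tau=\theta/5,\qquad M=L_g-\tau L_h\succeq0,\qquad m_i=\sum_j(g_{ij}+\tau h_{ij})d_{ij}^2 .$$
Then $|m|=2(G+\tau H)$. Discard the points with $m_i=0$. Let $A=D^{-1}M$ and $P_t=e^{-tA}$.

**Step 1: a heat kernel bound.** We claim that, for every point $o$ and all $s,t>0$,
$$\sum_j|P_t(o,j)|\Big(1+\frac{d_{oj}}s\Big)\le R_o\exp\Big(\frac{2t}{\theta s^2}\Big). \tag{4}$$
We use Davies's method of conjugating by a weight [Dav87]. Let $\phi_j=1+d_{oj}/s$, $\Phi=\operatorname{diag}(\phi)$ and $T=\Phi^{-1}A\Phi$. Then
$$(f^{[p-1]})^{\mathsf T}DTf=\sum_{i<j}(g_{ij}-\tau h_{ij})\,(\phi_if_i-\phi_jf_j)\Big(\frac{f_i^{[p-1]}}{\phi_i}-\frac{f_j^{[p-1]}}{\phi_j}\Big). \tag{5}$$

Consider one pair, and name its points so that $r=\phi_j/\phi_i\ge1$. The triangle inequality gives $r-1\le d_{ij}/s$. Write
$$a=f_i,\qquad b=f_j,\qquad S=|a|^p+|b|^p,\qquad Z=(a^{[p/2]}-b^{[p/2]})^2 .$$
The product of the last two factors in (5) is $E_r=(a-rb)(a^{[p-1]}-b^{[p-1]}/r)$. Expanding gives
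$$E_r-E_1=(r-1)\,ab\,\big(|b|^{p-2}-|a|^{p-2}\big)-\frac{(r-1)^2}r\,ab^{[p-1]} .$$

For $x\ge y\ge0$ we have $xy(x^{p-2}-y^{p-2})\le x^2(x^{p-2}-y^{p-2})\le x^p-y^p$. We also have $\big||a|^p-|b|^p\big|\le\sqrt{2ZS}$ and $|a||b|^{p-1}\le S$. Therefore
$$|E_r-E_1|\le(r-1)\sqrt{2ZS}+(r-1)^2S\le\frac\theta2Z+\frac2\theta(r-1)^2S .$$
Lemma 8 now gives
$$\frac\theta2Z-\frac{2d_{ij}^2}{\theta s^2}S\ \le\ E_r\ \le\ \frac52Z+\frac{2d_{ij}^2}{\theta s^2}S .$$

In (5), use the lower bound for the $g$ terms and the upper bound for the $h$ terms. Since $5\tau/2=\theta/2$, the sum is at least
$$\frac\theta2\,(f^{[p/2]})^{\mathsf T}(L_g-L_h)f^{[p/2]}-\frac2{\theta s^2}\sum_im_i|f_i|^p\ \ge\ -\frac2{\theta s^2}\|f\|_p^p .$$
By Lemma 9(b), $\|\Phi^{-1}P_t\Phi\|_p\le\exp(2t/(\theta s^2))$. Since $\phi_o=1$, Lemma 9(a) applied to row $o$ proves (4).

**Step 2: the rows of the square root.** Let $W_o(t)=\sum_j|P_t(o,j)|\,d_{oj}$. We have three bounds.

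- Taking $s=\sqrt{2t/\theta}$ in (4) gives $W_o(t)\le eR_o\sqrt{2t/\theta}$.
- Letting $s\to\infty$ in (4) gives $W_o(t)\le R_o\Delta$.
- Nonzero distances are at least $1$, so $\|A\|_\infty\le2$. For $t\le1$ this gives $W_o(t)\le\Delta\|P_t-I\|_\infty\le\Delta(e^{2t}-1)\le7t\Delta$.

In (1), use the third bound for $t\le\Delta^{-2}$, the first for $\Delta^{-2}\le t\le\Delta^2$, and the second for $t\ge\Delta^2$. This gives
$$\sum_j|B_{oj}|\,d_{oj}\le\frac{14+4eR_o\sqrt{2/\theta}\,\ln\Delta+2R_o}{2\sqrt\pi}\le\frac{5R_o(1+\ln\Delta)}{\sqrt\theta}. \tag{6}$$

**Step 3: sampling.** Define $Q(u)=-\frac12\sum_{j,l}u_ju_ld_{jl}^2$. For each $o$, consider the matrix with entries $\frac12(d_{oj}^2+d_{ol}^2-d_{jl}^2)$. It is $(k-1)$-locally PSD, because its small principal submatrices are Gram matrices with origin $o$. Its diagonal entries are $d_{oj}^2$, and its quadratic form equals $Q$ on vectors whose coordinates sum to zero.

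Since $A\mathbf 1=0$, we have $B\mathbf 1=0$, so every row $b_o$ sums to zero. By Lemma 9(c), Lemma 7, (6) and Lemma 9(a),
$$G-\tau H=\sum_om_oQ(b_o)\ge-\frac{25\,n^\alpha(1+\ln\Delta)^2}{\theta\,(k-2)}\,|m|\ge-\frac{G+\tau H}3 .$$
Hence $H\le2G/\tau=10G/\theta$. ∎

### 5.2 Proof of Theorem 4

We may assume that $n$ is large. Set $\alpha=\ln k/(2\ln n)$ and $J=\lceil\ln n\rceil$. Then $n^\alpha=\sqrt k$ and $\theta\ge\alpha$.

For $\Delta=n^{J+1}$, the right side of the hypothesis of Proposition 10 is $O(\sqrt k\,\ln^5n)$. The hypothesis therefore holds, since $k\ge(\ln n)^{11}$. So every subset of $V$ with aspect ratio at most $n^{J+1}$ embeds with distortion at most
$$K=\sqrt{20\ln n/\ln k}.$$

It remains to combine the scales. We use the Johnson–Lindenstrauss extension theorem [JL84]: a map from at most $n$ points of a metric space into Hilbert space extends to the whole space, with its Lipschitz constant multiplied by $O(\sqrt{\ln n})$.

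**One band of scales.** Fix $\ell\in\mathbb Z$, and put $r=n^\ell$ and $R=n^{\ell+J}$. Join two points when their distance is at most $R$, and let $U$ be a connected component. Its diameter is at most $nR$.

Let $N$ be a maximal $r$-separated subset of $U$. Its aspect ratio is at most $n^{J+1}$. Hence there is a map $\psi$ from $N$ to Hilbert space with $d(x,y)\le\|\psi(x)-\psi(y)\|\le Kd(x,y)$.

Give length zero to the pairs in $U$ at distance at most $r/n^2$, and length $d$ to all other pairs. Let $\rho$ be the resulting shortest-path pseudometric. Then $d-r/n\le\rho\le d$, so $\rho\ge d/2$ on $N$. Applying the extension theorem in the metric quotient of $(U,\rho)$, we extend $\psi$ to $U$ with $\rho$-Lipschitz constant $O(K\sqrt{\ln n})$.

Every point of $U$ is within distance $r$ of $N$, and $K\sqrt{\ln n}=o(n)$. So all $x,y\in U$ with $d(x,y)\ge nr$ satisfy
$$d(x,y)/2\le\|\psi(x)-\psi(y)\|\le2Kd(x,y).$$
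Define $\psi$ in this way on every component.

The Gaussian kernel is positive definite, so there is a map $\Psi$ into Hilbert space with $\langle\Psi(u),\Psi(v)\rangle=R^2e^{-\|u-v\|^2/R^2}$. The distance $\|\Psi(u)-\Psi(v)\|$ lies between $1$ and $\sqrt2$ times $\min\{\|u-v\|,R\}$.

Put $F_\ell=\Psi\circ\psi$. For a pair at distance $d$, the quantity $\|F_\ell(x)-F_\ell(y)\|$ is:

1. zero, if $d\le n^{\ell-2}$;
2. $O(K\sqrt{\ln n})\,d$, if $n^{\ell-2}<d<n^{\ell+1}$;
3. between $d/2$ and $3Kd$, if $n^{\ell+1}\le d\le n^{\ell+J}$;
4. at most $2n^{\ell+J}$, if $d>n^{\ell+J}$.

In the first three cases the two points lie in the same component.

**All scales.** Fix a point $x_0$, and let
$$F(x)=J^{-1/2}\bigoplus_{\ell\in\mathbb Z}\big(F_\ell(x)-F_\ell(x_0)\big).$$
For a given pair, case 2 occurs for at most three values of $\ell$. Case 3 occurs for $J-1$ or $J$ values. The squared contributions in case 4 are bounded by a geometric series with sum $O(d^2)$. Hence
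$$\Omega(d^2)\le\|F(x)-F(y)\|^2\le O(K^2d^2).\qquad∎$$

### 5.3 Proof of Corollary 5

Take a level-$k$ solution with values in $\{\pm1\}$, and identify points at distance zero. Since $d_{ij}=\frac14\tilde{\mathbb E}(x_i-x_j)^2$, every $k$ points of the metric $\sqrt d$ are Euclidean. Theorem 4 gives vectors $v_i$ with
$$d_{ij}\le\|v_i-v_j\|^2\le(C/\alpha)\,d_{ij},$$
where $C$ is an absolute constant.

(a) Apply $L_g\succeq\lambda L_h$ to each coordinate of these vectors. This gives $(C/\alpha)\sum g_{ij}d_{ij}\ge\lambda\sum h_{ij}d_{ij}$.

(b) We use the following theorem of Chang, Naor and Ren [CNR24]. Suppose an $n$-point metric space has an injection $v$ into Hilbert space such that, for some $0<s<1$,
$$d_{ij}\le s\,d_{il}\quad\Longrightarrow\quad\|v_i-v_j\|\le\tfrac12\|v_i-v_l\| .$$
Then its Euclidean distortion is $O_s(\sqrt{\log n})$.

Our $d$ is a metric, and the hypothesis holds with $s=\alpha/(4C)$. Every finite Euclidean metric is a nonnegative combination of cut metrics. One of those cuts therefore has ratio at most $O_\alpha(\sqrt{\log n})$ times that of $d$. ∎

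The same argument shows that a metric whose $n^\alpha$-point subsets embed isometrically in $\ell_1$ has Euclidean distortion, and hence $\ell_1$ distortion, $O_\alpha(\sqrt{\log n})$. This improves the $O(\log n)$ bound of [CMM10].

## 6. Sums of squares: proof of Theorem 6

**A bound for small polynomials.** Every multilinear polynomial $h$ of degree at most $2d$ satisfies
$$|\tilde{\mathbb E}h|\le C_d\,(n/k)^{2d}\max_{\{\pm1\}^n}|h| . \tag{7}$$
To see this, let $h_j$ be the homogeneous part of $h$ of degree $j$. For $x\in\{\pm1\}^n$, the polynomial $z\mapsto h(zx)$ is bounded by $\max|h|$ on $[-1,1]$. Its coefficients $h_j(x)$ are therefore $O_d(\max|h|)$.

Choose a uniformly random $k$-set $S$, draw $x_S$ from $\mu_S$, and draw the other coordinates uniformly and independently. The expectation of $h_j$ under this distribution is $\binom kj\binom nj^{-1}\tilde{\mathbb E}h_j$, and its absolute value is at most $\max|h_j|$. Summing the resulting bounds over $j$ gives (7).

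**An approximate square root.** Let $m_S=\sum_T|G_{ST}|$, discard the zero rows, and put $A=D^{-1}G$. Then $|m|\le1$, $\|A\|_\infty\le1$, and the spectrum of $A$ lies in $[0,1]$.

Write $\sqrt{1-u}=1-\sum_{j\ge1}c_ju^j$, where $c_j\ge0$ and $\sum_j c_j=1$. Let $t=\lceil\frac12\ln n\rceil$, and define
$$P(z)=\sqrt2\,\Big(1-\sum_{j=1}^tc_j\big(1-\tfrac{z+\varepsilon}2\big)^j\Big),\qquad E(z)=P(z)^2-z-\varepsilon .$$
On $[0,1]$ we have $|E(z)|\le4(1-\varepsilon/2)^t\le4n^{-\varepsilon/4}$. The matrix $B=P(A)$ satisfies $\|B\|_\infty\le3(3/2)^t=O(n^{1/4})$, and
$$G=B^{\mathsf T}DB-\varepsilon D-DE(A).$$

Pair this identity with $X_{ST}=\tilde{\mathbb E}x^Sx^T$, which is $\lfloor k/d\rfloor$-locally PSD with unit diagonal. The left side gives $\tilde{\mathbb E}f$. The three terms on the right are bounded as follows.

- By Lemma 7, $\langle B^{\mathsf T}DB,X\rangle\ge-O_d(\sqrt n/k)=-o(1)$.
- We have $\langle\varepsilon D,X\rangle=\varepsilon|m|\le\varepsilon$.
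- We have $\langle DE(A),X\rangle=\tilde{\mathbb E}h$, where $h(x)=v^{\mathsf T}DE(A)v$ and $v=(x^S)_S$. On the cube, $v^{\mathsf T}Dv\le1$, so $|h|\le4n^{-\varepsilon/4}$. By (7), $|\tilde{\mathbb E}h|=O_d(n^{\varepsilon/5-\varepsilon/4})=o(1)$.

Hence $\tilde{\mathbb E}f\ge-\varepsilon-o(1)$. ∎

## 7. Scope and open questions

These theorems concern the strength of linear relaxations. They do not give algorithms faster than the SDP.

Polynomially many levels are necessary [CMM09], but I have not proved that the exponent must tend to $1$ as the ratio tends to $c_{\rm GW}$. I also do not know whether the coefficient bound in Theorem 6 can be removed.

Finally, does Theorem 4 have an analogue for $\ell_1$, with distortion $O(\log n/\log k)$? That would give a constant-factor approximation to the value of Sparsest Cut in subexponential time.
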